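# Exact Fully Dynamic Minimum Cut in Subpolynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We maintain the exact edge connectivity of an unweighted multigraph under edge insertions and deletions in $2^{O(\log^{3/4}n)}=n^{o(1)}$ amortized time per update, with no restriction on the connectivity. The best previous bound for unrestricted connectivity was $\tilde O(n^{12/13})$, for simple graphs. The algorithm is randomized, reports a minimum cut on request, and works against an adaptive adversary. As a consequence, the maximal $k$-edge-connected subgraphs of an unweighted graph, for any $k$, and all of its exact edge strengths can be computed in almost-linear time.

## 1. Introduction

The fully dynamic minimum cut problem is to maintain the edge connectivity $\lambda$ of an $n$-vertex graph under edge insertions and deletions. The main previous exact algorithms are the following.

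| Source | Update time | Restriction |
|---|---|---|
| Thorup [Tho07] | $\tilde O(\sqrt n)$ | $\lambda\le \mathrm{polylog}\,n$ |
| de Vos, Christiansen [dVC25] | $\tilde O(\lambda_{\max}^{5.5}\sqrt n)$ | $\lambda\le\lambda_{\max}$ |
| Jin, Sun, Thorup [JST24] | $n^{o(1)}$ | $\lambda\le(\log n)^{o(1)}$ |
| El-Hayek, Henzinger, Li [EHL26] | $n^{o(1)}$ | $\lambda\le 2^{O(\log^{3/4-c}n)}$, $c>0$ |
| Goranci et al. [GHN+23] | $\tilde O(n)$ | simple graphs |
| Kenneth-Mordoch, Krauthgamer [KK26] | $\tilde O(n^{12/13})$ | simple graphs |
| [KK26] | $\tilde O(n/\Delta)$ | simple graphs, minimum degree $\ge\Delta$ |
| [KK26] | $\tilde O(n^{3/2})$ | unweighted multigraphs |

For unrestricted $\lambda$, subpolynomial update time was known for $(1+o(1))$-approximation [EHL25, EHL26] and for insertions only [GHT16]. We obtain it for the exact, fully dynamic problem.

Throughout, $\tilde O$ hides polylogarithmic factors and $\hat O$ hides factors $2^{O(\log^{3/4}n)}$.

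**Theorem 1.** Let $H$ be an unweighted multigraph on $n$ vertices that starts with no edges and undergoes $N\le\mathrm{poly}(n)$ edge insertions and deletions. There is a Monte Carlo algorithm that outputs the edge connectivity $\lambda$ of $H$ after every update, in total time $\hat O(n+N)$. On request, it lists the edges of a minimum cut in time $\hat O(1+\lambda)$, or a side $S$ of that cut in time $\hat O(|S|)$. These guarantees hold with high probability, even if the updates depend on earlier outputs.

Our bound is randomized and amortized, whereas several bounds in the table are deterministic or worst-case. Arbitrary edge weights cannot be allowed unless the OMv conjecture fails, by a lower bound of Nanongkai and Saranurak (see [GHT16]).

The *strength* of an edge is the largest $k$ such that the edge lies in a $k$-edge-connected subgraph.

**Corollary 2.** In an unweighted multigraph with $m\le\mathrm{poly}(n)$ edges, the maximal $k$-edge-connected subgraphs for any given $k$, and the exact strengths of all edges, can be computed with high probability in time $\hat O(n+m)$.

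For general $k$, the previous bounds were $\tilde O(m\cdot\min\{m^{3/4},n^{4/5}\})$, which also allows weights [NS23], and $\tilde O(m+n^2/k)$ for simple graphs [HKMR25]. Almost-linear time was known for small $k$ [SY23].

### Approach

We start from the method that Cen, Li and Panigrahi [CLP22] use to compute extreme sets in a static graph. They treat one scale of cut values at a time. Following Karger [Kar00], they sample and pack trees so that each relevant cut is described by two edges. Their key step breaks these two-edge cuts into independent problems, each on a *pair of paths*. We construct a decomposition into pairs of paths that can be maintained under updates.

1. **A slowly changing guide (Section 3).** At scale $k\approx\lambda$, add to a packed tree a sample of the edges at rate $1/(4k)$. With constant probability, the minimum cut still has at most two edges in this guide graph $\Gamma$. Moreover, every cut of $H$ is at most $\tilde O(k)$ times its size in $\Gamma$. The guide changes only $\tilde O(1)$ times per $k$ updates, so each change can pay for handling $\hat O(k)$ edges of $H$.

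2. **A local decomposition (Section 5).** Using the expander hierarchy [GRST21] of $\Gamma$, we arrange its two-edge cuts into products of two chains. An update to $H$ may change the values of $\Theta(n^2)$ such cuts, but it requires work on only $\hat O(1)$ pieces of the decomposition.

3. **The two-path problem (Section 4).** The cut values on a product of two chains form a Monge matrix, as observed by Mukhopadhyay and Nanongkai [MN20]. We maintain its minimum in subpolynomial time.

Amortizing a rebuild over $\Theta(\lambda)$ updates also appears in [KK26], where the whole structure is rebuilt. Local enumeration of small cuts in expanders is used in [JST24, EHL25, EHL26].

## 2. Preliminaries

All graphs have vertex set $V=\{1,\dots,n\}$, with $n\ge2$. Parallel edges are allowed, loops are ignored, and every inserted edge has a distinct name. We write $\partial_G(S)$ for the set of edges of $G$ with exactly one end in $S$, and $\delta_G(S)=|\partial_G(S)|$. "With high probability" (whp) means with probability at least $1-n^{-a}$ for any desired constant $a$. The letter $C$ denotes a sufficiently large constant.

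We use four published results.

**(T1) Sampling** [Kar99]. Suppose a graph has edge connectivity $\lambda$ and each edge is kept independently with probability $p\ge\min\{1,C\ln n/\lambda\}$. Then whp every cut has between $0.9$ and $1.1$ times its expected size.

**(T2) Tree packing** [NW61, Tut61]. A $2c$-edge-connected multigraph has $c$ edge-disjoint spanning trees.

**(T3) Dynamic forests** [HLT01]. A minimum spanning forest can be maintained in $\tilde O(1)$ amortized time per edge update.

**(T4) Expander hierarchy** [GRST21, Theorem 1.1 and Section 2.1]. For a dynamic unweighted multigraph $\Gamma$ with $\mathrm{poly}(n)$ edges, one can whp explicitly maintain, in $\hat O(1)$ amortized time per update, a rooted forest $\mathcal T$ of depth $O(\log n)$ with leaf set $V$. When $\Gamma$ is connected, $\mathcal T$ is a tree with the following properties, where $V_x$ is the set of leaves below node $x$.

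- Each $\Gamma[V_x]$ is connected, and the edge from $x$ to its parent has capacity $\delta_\Gamma(V_x)$.
- For a fixed $q_0=\hat O(1)$ and every $S\subseteq V$, some cut of $\mathcal T$ of capacity at most $q_0\,\delta_\Gamma(S)$ separates $S$ from $V\setminus S$.

The first property holds because each level of the hierarchy contracts expanders of the previous level, keeping parallel edges. The second is its tree sparsifier guarantee. Since the maintenance is explicit, the amortized number of changes to $\mathcal T$ is also $\hat O(1)$.

### A canonical minimum cut

For $\emptyset\ne S\subsetneq V$, let
$$w(S)=n\,\delta_H(S)+|S|.$$
The minimizers of $w$ are the smallest sides of minimum cuts. They are extreme sets in the sense of [CLP22].

**Lemma 3.** Distinct minimizers of $w$ are disjoint.

*Proof.* Distinct minimizers $A,B$ have equal size, so $A\setminus B$ and $B\setminus A$ are nonempty. Posi-modularity gives
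$$\delta_H(A\setminus B)+\delta_H(B\setminus A)\le\delta_H(A)+\delta_H(B)=2\lambda.$$
Hence $\delta_H(A\setminus B)=\lambda$, and minimality of $|A|$ gives $A\setminus B=A$. ∎

The *key* of $S$ is the pair $(w(S),\min S)$, ordered lexicographically. By Lemma 3, a unique set $S^*$ has the least key. Our algorithm always reports $S^*$.

## 3. Reduction to a slowly changing guide

A *guide* is a multigraph $\Gamma=T\sqcup R$, where $T$ is a spanning tree on $V$ and $R$ is a set of further edges. It need not be a subgraph of $H$. A set $\emptyset\neq S\subsetneq V$ is a *small bond* of $\Gamma$ if $\delta_\Gamma(S)\le2$ and both $\Gamma[S]$ and $\Gamma[V\setminus S]$ are connected.

Sections 4–6 prove the following theorem.

**Theorem 4.** Let $H$ start with no edges and let $\Gamma$ start as a tree. Consider a fixed sequence of operations, each of which is either one edge update to $H$ or a batch of edge updates to $T$ and $R$. Let $N_H,N_\Gamma\le\mathrm{poly}(n)$ be the total numbers of edge updates of the two kinds. Suppose that, for a given $1\le\kappa\le\mathrm{poly}(n)$, after every operation $\Gamma$ is a guide and
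$$\delta_H(S)\le\kappa\,\delta_\Gamma(S)\qquad\text{for all }S\subseteq V.\tag{1}$$
Then whp, in total time $\hat O(N_H+\kappa(n+N_\Gamma))$, we can maintain a *proposal*. This is either nothing or an implicitly stored set $\emptyset\ne S\subsetneq V$ together with its key. Whenever $S^*$ is a small bond of $\Gamma$, the proposal is $S^*$. We can list $S$ in time $\hat O(|S|)$ and $\partial_H(S)$ in time $\hat O(\kappa)$.

We now derive Theorem 1. We may assume that an upper bound $N\ge n$ on the number of updates is known, by restarting whenever that number doubles. Then $\lambda\le2N/n$ at all times. For now, assume that the update sequence is fixed in advance.

For each power of two $k$ with $1\le k\le2N/n$, maintain the following.

- A *skeleton*, containing each edge of $H$ independently with probability $p=\min\{1,C\ln n/k\}$.
- Trees $T_1,\dots,T_t$, where $t=\Theta(\log^2n)$. Add to the skeleton a fixed spanning path of dummy edges. Let $\ell_i(e)$ be the number of trees among $T_1,\dots,T_i$ that contain $e$. Then $T_i$ is the minimum spanning tree under the order that puts dummy edges last and otherwise compares $\ell_{i-1}$, breaking ties by name.
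- $\Theta(\log n)$ independent sets $R$, each containing every edge of $H$ independently with probability $1/(4k)$.

All random choices for an edge are made when it is inserted. The *guides of scale $k$* are all the graphs $T_i\sqcup R$.

The next lemma is essentially from [Kar00, TK00, Tho07].

**Lemma 5.**

(a) A skeleton update changes $\tilde O(1)$ tree edges and takes $\tilde O(1)$ amortized time.

(b) If $k\le\lambda<2k$, then whp $\delta_{T_i}(S^*)\le2$ for some $i$.

*Proof.* (a) Let $\ell_i$ and $\ell_i'$ be the loads with and without a skeleton edge $g$. We show by induction that $\ell'_i(e)\ge\ell_i(e)$ for all $e\ne g$. The only case to check is $\ell'_{i-1}(e)=\ell_{i-1}(e)$ and $e\in T_i$. Then $e$ is the first edge across some cut. Without $g$, no other remaining edge has a smaller load than before. So $e$ is still first across that cut and is chosen again.

Both load vectors sum to $i(n-1)$. They therefore differ on at most $\ell_i(g)\le i$ edges other than $g$. We update the trees in order using (T3), finding the changed loads from the changes to earlier trees. This takes $O(t^2)$ forest operations.

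(b) Let $c$ be the connectivity of the skeleton. By (T1), $1\le c=O(\log n)$, and at most $11c/9$ skeleton edges cross $S^*$. In particular, no dummy edge is used.

Apply (T2) to the skeleton with every edge doubled. It shows that, under any nonnegative weights, a minimum spanning tree has at most a $2/c$ fraction of the total weight. The tree $T_i$ is minimum for the weights $1.1^{\ell_{i-1}(e)}$. So $\Phi_i=\sum_e1.1^{\ell_i(e)}$, summed over skeleton edges, satisfies $\Phi_i\le(1+0.2/c)\Phi_{i-1}$. For $t\ge110\,c\ln N$ we get
$$\ell_t(e)\le\frac{\ln N+0.2\,t/c}{\ln1.1}\le\frac{2.2\,t}{c}.$$
The average of $\delta_{T_i}(S^*)$ is thus at most $2.2\cdot11/9<3$. ∎

**Lemma 6.** Whp, every guide of scale $k$ satisfies (1) at all times, with $\kappa=Ck\ln n$.

*Proof.* Fix a time and a guide, and condition on $T$, which is independent of $R$. Consider $\emptyset\ne S\subsetneq V$, and let $j=\delta_T(S)\ge1$. If $\delta_H(S)\le\kappa j$, then (1) holds for $S$.

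Otherwise $\delta_R(S)$ has mean $\mu=\delta_H(S)/(4k)\ge(C/4)j\ln n$. By a Chernoff bound, $\delta_R(S)\ge\mu/2$ except with probability $e^{-\mu/8}\le n^{-Cj/32}$. When $\delta_R(S)\ge\mu/2$, we have $\delta_H(S)\le8k\,\delta_R(S)\le\kappa\,\delta_\Gamma(S)$.

At most $2n^j$ sets have $\delta_T(S)=j$. Take a union bound over sets, guides and times. ∎

**Lemma 7.** If $k\le\lambda<2k$, then whp $S^*$ is a small bond of some guide of scale $k$.

*Proof.* Fix a tree $T$ given by Lemma 5(b). A set $R$ avoids $\partial_H(S^*)$ with probability at least $1-\lambda/(4k)\ge1/2$. If $\delta_T(S^*)=1$, this suffices.

Otherwise, removing the two crossing edges leaves three subtrees, with vertex sets $A,M,B$, and the cut is $(M,A\cup B)$. The number of edges of $H$ between $A$ and $B$ is
$$\tfrac12\bigl(\delta_H(A)+\delta_H(B)-\lambda\bigr)\ge k/2.$$
So $R$ contains one of them with probability at least $1-e^{-1/8}>1/9$, independently of the first event. Each $R$ therefore succeeds with probability at least $1/18$. ∎

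**Proof of Theorem 1.** Run Theorem 4 on each of the $O(\log^4n)$ guides. On an insertion, update the guide first and then $H$. On a deletion, use the opposite order. By Lemma 6, (1) then also holds between the two steps.

By Lemma 5(a) and a Chernoff bound, a guide of scale $k$ has $N_\Gamma=\tilde O(N/k)$ whp. Its total cost is $\hat O(N+k(n+N/k))=\hat O(N)$, because $kn\le2N$.

We also maintain a spanning forest of $H$ by (T3), stored in Euler-tour trees, and a heap of its components. If $H$ is disconnected, then $\lambda=0$ and $S^*$ is the component of least key. Otherwise, by Lemma 7, the proposal of least key is $S^*$, and $\lambda=\lfloor w(S^*)/n\rfloor$. To list the cut, use a guide that proposes this key and has scale $k\le\lambda$.

Finally, sort all output lists. The correct outputs are then determined by the current graph. Fix the coins of an adaptive adversary, and consider the updates it produces when given correct outputs. This sequence is independent of our coins, so whp the algorithm is correct and fast on it. In that event, the real interaction produces exactly this sequence. ∎

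## 4. Two data structures

### 4.1 Dynamic Monge matrices

A matrix $f$ is *Monge* if $f(i,j)+f(i',j')\le f(i,j')+f(i',j)$ whenever $i<i'$ and $j<j'$. A *rectangle query* asks for a minimum entry, with its position, in a product $I\times J$ of intervals. We write $[P]$ for the indicator of a statement $P$.

**Lemma 8.** Let $f_0$ be a Monge matrix with at most $n$ rows and columns, given by an oracle that answers rectangle queries in $\tilde O(1)$ time. Suppose that each of at most $\mathrm{poly}(n)$ updates adds $O(1)$ terms of the form $\alpha\,[i>a]\,[j>b]$ and leaves the matrix Monge. Then, with no preprocessing, updates and rectangle queries take $2^{O(\sqrt{\log n}\log\log n)}=\hat O(1)$ amortized time.

*Proof.* The first step uses lower envelopes, as in the static structure of [KMNS12].

*Gluing blocks.* Suppose the rows of a Monge matrix are partitioned into intervals, called row blocks, and the columns into $t$ column blocks. Suppose an oracle answers queries contained in one row block and one column block. We show how to answer queries contained in one row block, with arbitrary $J$. This takes $\tilde O(t)$ oracle calls for preprocessing and $O(\log n)$ calls per query.

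Build a balanced binary tree on the column blocks. For a node $U$, let $\beta_U(i)$ be the block containing the leftmost minimum of row $i$ among the columns of $U$. The Monge inequality implies that $\beta_U$ is nondecreasing. So the rows split into *runs* on which $\beta_U$ is constant, with at most one run per block of $U$.

We compute the runs bottom-up. The rows whose leftmost minimum lies in the left child of $U$ form a prefix. Given the runs of the two children, binary search finds this prefix with two oracle calls per step. For each run contained in a row block, one more call gives the minimum over that run and its column block. Store these minima in a range-minimum structure at $U$.

Now let $I$ lie in a row block. The runs of $U$ contained in $I$ are handled by one range-minimum query. At most two other runs meet $I$, and each needs one oracle call. An arbitrary $J$ consists of $O(\log n)$ nodes $U$ and at most two partial blocks. This proves the claim.

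*Applying a batch.* Let $f_s$ be the matrix after $s$ updates, and suppose we have a rectangle oracle for $f_s$. The difference $f_{s+t}-f_s$ is constant on each cell of a grid with $O(t)$ row blocks and $O(t)$ column blocks. A static range tree, built in $\tilde O(t)$ time, evaluates this difference in $\tilde O(1)$ time. So a query to $f_{s+t}$ within one cell takes one query to $f_s$.

Glue the column blocks. Then apply the gluing step to the transpose, treating all original columns as one block. This gives a rectangle oracle for $f_{s+t}$. For some $L=\mathrm{polylog}\,n$, building it takes $tL$ steps and a query takes $L$ steps, where a call to the oracle for $f_s$ counts as one step.

*Scheduling.* Write times in base $B=2^{\lceil\sqrt{\log n}\rceil}$, using $d=O(\sqrt{\log n})$ digits. Let $s^-$ be $s$ with its last nonzero digit set to zero. At time $s$, build the oracle for $f_s$ on top of the oracle for $f_{s^-}$.

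Oracles are nested to depth at most $d$, so a query takes $L^{O(d)}$ time. Among the first $M$ times, at most $M/B^r$ have their last nonzero digit in position $r$, and each of these has $s-s^-<B^{r+1}$. The total building time is therefore at most $MBd\,L^{O(d)}$. ∎

### 4.2 Listing small boundaries

This is the XOR technique of [AGM12, KKM13].

**Lemma 9.** Let $G$ be a dynamic multigraph on $V$, let $F$ be a dynamic forest whose nodes include $V$, and let $K\ge1$. A *query set* $X$ consists of the vertices of $V$ in a union of components obtained by removing at most two edges from one tree of $F$. For a fixed polynomially long update sequence, we can whp support:

- updates to $G$ in $\tilde O(1)$ time;
- node and edge updates to $F$ in $\tilde O(K)$ time;
- computing $|X|$ and $\min X$ in $\tilde O(1)$ time, and listing $X$ in $\tilde O(|X|)$ time;
- listing $\partial_G(X)$ in $\tilde O(K)$ time, provided $\delta_G(X)\le K$.

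*Proof.* Store the Euler tours of $F$ in balanced search trees, with one designated occurrence of each vertex. A query set is a union of $O(1)$ tour intervals. Subtree counts and minima give the third operation.

In each of $O(\log n)$ independent repetitions, put each edge in a random one of $2\lceil K\rceil$ buckets. For each repetition and bucket, a vertex stores the XOR of the names of its incident edges in that bucket. Each search-tree node stores the XOR of these tables over its vertices. This gives the update bounds.

The XOR of the tables over $X$ cancels the edges inside $X$. If $\delta_G(X)\le K$, then whp each boundary edge is alone in its bucket in some repetition. We test every table entry for being the name of a current edge leaving $X$. There are only polynomially many possible query sets over the whole sequence, so whp this works for all of them. ∎

## 5. Decomposing the small bonds

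Fix a guide $\Gamma$ and its hierarchy $\mathcal T$, and set $q=2q_0$. Nothing in this section depends on $H$.

We identify a vertex set with the colouring that gives its members colour 1 and the other vertices colour 0. An edge is *bichromatic* if its ends have colours 0 and 1.

### 5.1 Clusters

A *cluster* is a singleton, or a set $V_x$ with $\delta_\Gamma(V_x)\le q$. A cluster $X$ is *light* if $\delta_\Gamma(X)\le q$, so only singletons can fail to be light. Under inclusion, the clusters form a tree with root $V$ and depth $O(\log n)$. Parents and children of clusters refer to this tree. A *port* of $X$ is a vertex of $X$ incident to an edge of $\partial_\Gamma(X)$.

A cluster may have many children, and we do not store child lists. The clusters containing a vertex are found by walking up $\mathcal T$. Any desired number $r$ of children of a cluster, or all of them if there are fewer, are found in $\tilde O(r)$ time by searching down $\mathcal T$.

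**Lemma 10.** Let $\delta_\Gamma(S)\le2$ and let $X$ be a non-singleton cluster. There is a colour $c$ such that at most $q$ children of $X$ are not entirely of colour $c$, and all of these are light.

*Proof.* By (T4), the colouring $S$ extends to $\mathcal T$ so that the bichromatic tree edges have total capacity at most $q$. Let $x$ be the lowest node with $V_x=X$, and let $c$ be its colour. Every tree edge below $x$ has capacity at least 1.

For a child $Y$ of $X$, let $y$ be the highest node with $V_y=Y$. Nodes strictly between $x$ and $y$ do not represent clusters, so their parent edges have capacity greater than $q$. Hence the parent node of $y$ has colour $c$.

If $Y$ is not entirely of colour $c$, then the parent edge of $y$ or some edge below $y$ is bichromatic. These edge sets are disjoint for different children. If $Y$ is a singleton that is not light, all of these edges have capacity greater than $q$, so none is bichromatic. ∎

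### 5.2 Types and items

Let $X$ be a light cluster and $A\subseteq X$. The *cost* of $A$ is $\delta_{\Gamma[X]}(A)$. It is positive when both colours occur in $X$, since $\Gamma[X]$ is connected. The *type* of $A$ consists of its cost and its colouring of the ports of $X$. A type is *open* if its cost is 1 or 2 and both colours occur on the ports.

A light cluster has $O(q^2)$ open types. To see this, take a minimal subtree of $\Gamma[X]$ connecting the ports, and split it at ports and branch vertices into at most $2q$ paths. The port colouring is determined by the colour of one port and by the at most two paths that have an odd number of bichromatic edges.

We define *items* bottom-up. An item $I$ at a cluster $X$ will have a family $\mathcal F(I)$ of subsets of $X$, all of one type. Singletons have no items. Let $\mathcal F(X,\tau)$ be the union of the families of the items at $X$ of type $\tau$.

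Let $X$ be a non-singleton cluster. A *state* of a child $Y$ is either a colour or an open type $\tau$ with $\mathcal F(Y,\tau)\ne\emptyset$. In the second case, $Y$ is *split*. An assignment $I$ of states to all children defines the family $\mathcal F(I)$ of those $A\subseteq X$ that

- give all vertices of each unsplit child its assigned colour, and
- satisfy $A\cap Y\in\mathcal F(Y,\tau)$ for each split child $Y$ with state $\tau$.

The assignment fixes the colours of all ports of all children. So all members of $\mathcal F(I)$ have the same type, which we call the type of $I$. Its cost is the number of bichromatic $\Gamma$-edges between children plus the costs of the split children.

**Definition.** The assignment $I$ is an *item* if its cost is 1 or 2 and there is a *background colour* $c$ such that the *region* $W$, the set of children whose state is not $c$, satisfies both conditions below.

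1. $W$ consists of at most $q$ clusters, all light.
2. Either $W$ is connected, or every component of $W$ contains a port of $X$. Here two clusters are adjacent if a $\Gamma$-edge joins them.

We store an item by giving $c$, $W$ and the states on $W$. If both background colours are valid, we keep one of the two descriptions. This can happen only when $X$ has at most $2q$ children.

An item is *open* if its type is open, and *closed* otherwise. For a closed item, all ports of $X$ have one colour. We extend $A\in\mathcal F(I)$ to a set $\hat A\subseteq V$ by giving that colour to $V\setminus X$. For $X=V$, let $\hat A=A$. In either case $\delta_\Gamma(\hat A)\in\{1,2\}$.

An item is a *boundary item* if its region contains a port of $X$, and an *interior item* otherwise. Every open item is a boundary item. An interior item is closed, its region is connected, and its sets $\hat A$ have the background colour everywhere outside the region.

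**Lemma 11 (coverage).** Every small bond $S$ equals $\hat A$ for some closed item $I$ and some $A\in\mathcal F(I)$.

*Proof.* Choose a minimal cluster $X^*$ that contains both colours but does not have both colours on its ports. One exists because $V$ qualifies. We show by induction that, for every cluster $X\subseteq X^*$ containing both colours, $S\cap X$ belongs to the family of an item at $X$.

A child of $X$ that contains both colours has an open type, by minimality of $X^*$. By induction, $S$ therefore defines an assignment whose family contains $S\cap X$. Its cost is 1 or 2. Lemma 10 gives a background colour satisfying condition 1.

For condition 2, suppose a component $W_1$ of the region contains no port of $X$. Let $Z\ne\emptyset$ be the set of non-background vertices in its clusters. Every $\Gamma$-neighbour of $Z$ outside $Z$ has the background colour. Both sides of $S$ are connected, so $Z$ is an entire side. Hence $W=W_1$. This completes the induction.

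The item at $X^*$ is closed. If $X^*\neq V$, consider the vertices of $X^*$ whose colour differs from that of the ports. They have no neighbours outside $X^*$, so they form an entire side of $S$. Thus the extension of $S\cap X^*$ is $S$. ∎

**Lemma 12 (locality).** A light cluster lies in the regions of $\hat O(1)$ items, and a cluster has $\hat O(1)$ boundary items. Given access to the $\Gamma$-boundaries and possible states of the relevant light children, either list can be computed in $\hat O(1)$ time.

*Proof.* First we list the descriptions whose region is connected and contains a given child $Y$ of $X$. Guess the background colour and the state of $Y$, and search outward from $Y$, scanning the boundary edges of each cluster known to be in the region.

When a scanned edge leads to a sibling $Z$ that has no state yet, give $Z$ the colour of the near end of the edge. Allow at most two exceptional steps, at which the state of $Z$ is guessed instead. Add $Z$ to the region if its state is not the background colour. Abort if condition 1 fails. At the end, give all remaining children the background colour implicitly, and check the cost.

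There are at most $q^2$ steps and $O(q^2)$ states per child, so there are $q^{O(1)}$ guesses. Every desired description is found. Indeed, an exception is needed only when $Z$ is split or the scanned edge is bichromatic, and distinct exceptions account for distinct units of cost.

Now consider a disconnected region. Each component alone, with the background colour elsewhere, has cost at least 1. These costs add up, since no $\Gamma$-edge joins two components. So there are exactly two components, each of cost 1 and each containing a port of $X$. To find these items, run the search from each of the at most $q$ light children that contain a port of $X$, and test all pairs of results. The same searches also find all boundary items with connected regions. ∎

**Lemma 13 (chains and successors).** Let $\tau$ be an open type of $X$.

(a) If $\tau$ has cost 1, then $\mathcal F(X,\tau)$ is a chain under inclusion. The families of the items of type $\tau$ partition it into intervals.

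(b) If $\tau$ has cost 2, then at most one item at the parent of $X$ gives $X$ the state $\tau$.

*Proof.* (a) Two sets $A,A'$ of type $\tau$ contain a common port and omit a common port. If they were not nested, they would divide $X$ into four nonempty parts with at most two $\Gamma$-edges between the parts. This contradicts the connectivity of $\Gamma[X]$.

A set determines the states of all children, so distinct items have disjoint families. An item $I$ of cost 1 has either a single set or exactly one split child $Y$. In the second case, take a set of the chain lying between two members of $\mathcal F(I)$. It agrees with them outside $Y$ and on the ports of $Y$, and it has cost 1 in $Y$. So it defines the same states and belongs to $\mathcal F(I)$.

(b) The state $\tau$ uses the whole cost. Hence all other children are unsplit, and no edge between children is bichromatic. The parent induces a connected subgraph, so the port colours of $X$ determine all other states. ∎

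If the item in (b) exists, we call it the *successor* of each item of type $\tau$ at $X$.

Since an item has cost at most 2, it has one of two shapes.

- A **grid** has at most two split children, each of cost 1. Its family is a product of at most two chains. We index it by pairs $(i,j)$, with each chain in increasing order. A missing chain has a single index.
- A **relay** has exactly one split child, of cost 2.

The grids are our problems on pairs of paths. The relays carry their optima up the hierarchy.

## 6. Proof of Theorem 4

### 6.1 What is stored

For each light cluster we store its size, its $\Gamma$-boundary, its boundary items, and the items whose regions contain it. These lists also give the successors.

We keep two instances of Lemma 9:

- one with forest $\mathcal T$, graph $H\sqcup\Gamma$ and $K=(\kappa+1)q$;
- one with forest $T$, graph $H$ and $K=2\kappa$.

By (1), the first lists both boundaries of any light cluster in $\hat O(\kappa)$ time. The second handles any set $\hat A$, given its at most two bichromatic $\Gamma$-edges and the colours of their ends.

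The values defined below count a set of *registered* edges of $H$. Between operations, all edges of $H$ are registered.

**Chain values.** For $A\subseteq X$, let
$$g_X(A)=|A|+n\cdot\#\{\text{bichromatic registered edges with both ends in }X\}.$$
Each chain $\mathcal F(X,\tau)$ from Lemma 13(a) is stored in a persistent balanced tree. The entry for $A$ holds $g_X(A)$ and the bichromatic edge of $\Gamma[X]$, with the colours of its ends. With path copying and lazy additions, these trees support snapshots, concatenation, range addition and range minimum in $O(\log n)$ time.

**Item values.** For an item $I$ at $X$, define an *outer colouring* $\chi_I:V\setminus X\to\{0,1,\bot\}$ as follows.

- If $I$ is closed, $\chi_I$ is the colour of the ports.
- If $I$ has a successor $I'$ at the parent $X'$, then $\chi_I$ follows the states of $I'$ on $X'\setminus X$, and equals $\chi_{I'}$ outside $X'$.
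- Otherwise $\chi_I=\bot$.

An edge with an end coloured $\bot$ is not bichromatic. We do not store $\chi_I$; we evaluate it at a vertex in $\hat O(1)$ time by following successors.

For $A\in\mathcal F(I)$, colour $X$ by $A$ and the other vertices by $\chi_I$. Put
$$f_I(A)=s_I(A)+n\cdot\#\{\text{bichromatic registered edges with at least one end in }X\},$$
where $s_I(A)=|A|$ if $I$ is open and $s_I(A)=|\hat A|$ if $I$ is closed. When all edges are registered, a closed item satisfies
$$f_I(A)=w(\hat A).\tag{2}$$

Let $I$ be a relay whose split child $Y$ has state $\tau$. It is the successor of every item $J$ of type $\tau$ at $Y$. Therefore
$$f_I(A)=f_J(A\cap Y)+o_I\qquad\text{when }A\cap Y\in\mathcal F(J).\tag{3}$$
The offset $o_I$ is $s_I(A)-|A\cap Y|$, plus $n$ times the number of bichromatic registered edges with an end in $X$ and no end in $Y$. It depends on neither $A$ nor $J$.

Each grid stores $f_I$ using Lemma 8, and each relay stores $o_I$. Every item also stores $\min f_I$ and a *witness*: the bichromatic edges of $\Gamma[X]$ for one minimizer, with the colours of their ends. A grid obtains these from a rectangle query and its chains. A relay obtains them from (3) by scanning $\hat O(1)$ items $J$.

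**The proposal.** A heap holds all closed items, each with the key of the set $\hat A$ described by its witness. At the end of each operation, we compute the keys of new or modified closed items, using (2) and Lemma 9. The top of the heap, if there is one, is the proposal. Lemma 9 gives the required listing times.

Suppose $S^*$ is a small bond. By Lemma 11, it is represented in some closed item $I$. Either $\mathcal F(I)$ has a single member, or all its members contain a common vertex, namely a colour-1 port of a split child. By Lemma 3 and (2), $S^*$ corresponds to the unique minimizer of $f_I$. Hence the proposal is $S^*$.

### 6.2 Updating $H$

**Lemma 14.** An edge $uv$ can be registered or unregistered in $\hat O(1)$ amortized time.

*Proof.* For every chain of every cluster containing $u$, compute the *rank* of $u$: the number of sets in the chain that omit $u$. We do this bottom-up, summing over the $\hat O(1)$ items $I$ that form the chain. If $u$ lies in the split child of $I$, the contribution is its rank in that child's chain. Otherwise the contribution is $0$ or $|\mathcal F(I)|$, according to the fixed colour of $u$. Do the same for $v$.

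If $u$ has rank $a$ in a chain, its colour in the $i$-th set is $[i>a]$. So each chain of a cluster containing both $u$ and $v$ needs one range addition.

Next consider $f_I$. The edge can contribute only if the cluster of $I$ contains $u$ or $v$. For an interior item, its region must also contain $u$ or $v$. By Lemma 12, only $\hat O(1)$ items remain, and the stored lists give them.

For a relay, adjust $o_I$ according to its definition. For a grid, the colour of each end is a constant (possibly $\bot$), or $[i>a]$, or $[j>b]$. If the ends lie in different split children, the edge contributes
$$n\bigl([i>a]+[j>b]-2[i>a][j>b]\bigr),$$
which is Monge. Otherwise it contributes a step function of at most one index, with at most two steps. The term $s_I$ is a function of $i$ plus a function of $j$. Thus $f_I$ is Monge for every set of registered edges, and the change is an update allowed by Lemma 8.

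Finally, recompute the minima and witnesses of these items bottom-up. ∎

An update to $H$ consists of Lemma 14 and an update to each instance of Lemma 9.

### 6.3 Updating $\Gamma$

Pass the batch to (T4). We keep a second copy of $\mathcal T$ and its Lemma 9 structure, and update that copy at the end of the operation. Both the old and the new hierarchy are then available.

*Mark* every node of $\mathcal T$ that was created or deleted, or whose parent, children or capacity changed. Also mark the leaves that are ends of updated $\Gamma$-edges. Then mark all ancestors of these nodes in both trees. Let $D$ be the number of marked nodes. By (T4), the sum of $D$ over all batches is $\hat O(n+N_\Gamma)$.

A cluster is *clean* if the lowest node representing it is unmarked, and *dirty* otherwise. An unmarked node has the same subtree before and after the batch. Hence:

- the two hierarchies have the same clean clusters;
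- all subclusters of a clean cluster are clean;
- a clean cluster keeps its induced subgraph in $\Gamma$, its $\Gamma$-boundary, its items and its chains.

We treat old and new dirty clusters as different objects, even when they are equal as sets.

A light child $Y$ of a dirty cluster $X$ is *touched* if $Y$ is dirty, or $Y$ contains a port of $X$, or $X$ has at most $2q$ children. A clean cluster counts as touched if it is touched in either hierarchy. There are $O(qD)$ touched clusters. They include every dirty light cluster other than $V$.

**Lemma 15.** The items whose regions contain no touched cluster are the same in both hierarchies. Each is either an item at a clean cluster, or an interior item with the same description and the same sets $\hat A$ in both.

*Proof.* A cluster that has a clean parent in one hierarchy has the same parent in the other. Such a cluster is not touched, and the claim for items at clean clusters follows.

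Let $I$ be an item at a dirty cluster $X$ of one hierarchy, and suppose no cluster of its region $W$ is touched. The clusters of $W$ are clean and contain no port of $X$. So $I$ is interior and $W$ is connected.

In the other hierarchy, each $Y\in W$ also has a dirty parent. Since $Y$ is not touched, that parent has more than $2q$ children, and no edge of $\partial_\Gamma(Y)$ leaves it. If $Y,Y'\in W$ are adjacent, the parent of $Y$ therefore meets $Y'$. By laminarity, it strictly contains $Y'$. By symmetry, the two parents are equal.

Thus all clusters of $W$ have a common parent $X'$ in the other hierarchy, and none contains a port of $X'$. Use the same background colour and the same states at $X'$. In both hierarchies, the bichromatic edges between children are exactly the bichromatic edges of $\bigcup_{Y\in W}\partial_\Gamma(Y)$. So the cost is unchanged, and we obtain an interior item at $X'$ with the same sets $\hat A$. Its description is unique because $X'$ has more than $2q$ children. ∎

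Call these items *preserved*. Call the other old items *obsolete* and the other new items *fresh*. The update has four steps.

1. Compute the sizes and $\Gamma$-boundaries of the new dirty light clusters, and find the touched clusters. List the obsolete items. List the fresh items by Lemma 12, processing the new dirty clusters bottom-up. Let $\mathcal U$ consist of the touched clusters and all clusters in the regions of obsolete or fresh items. Use Lemma 9 to list
$$E^*=\bigcup_{Y\in\mathcal U}\partial_H(Y).$$
2. Unregister every edge of $E^*$ in the old structure.
3. Discard the obsolete items and the chains of old dirty clusters. Install the fresh items and the chains of new dirty clusters, bottom-up.
4. Register every edge of $E^*$ in the new structure.

It remains to show that the preserved data stay correct in step 3, and that the new data can be initialized quickly. During that step, no registered edge leaves a cluster of $\mathcal U$.

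**Preserved data stay correct.** The values $g_X$ of a clean cluster depend only on its inside. The values and offset of a preserved interior item depend only on its description and its sets $\hat A$, which are unchanged.

Now let $J$ be an item at a clean cluster $X$, and let $Y\supseteq X$ be the maximal clean cluster containing it. The function $f_J$, and the offset $o_J$ if $J$ is a relay, could change only through a change in $\chi_J$. On $Y\setminus X$, this colouring is determined by items at clean clusters, so it is unchanged there. Outside $Y$ there are two cases.

- If $Y\in\mathcal U$, no registered edge leaves $Y$. Colours outside $Y$ are then irrelevant to $f_J$ and $o_J$.
- If $Y\notin\mathcal U$, every old or new item whose region contains $Y$ is a preserved interior item. So any sequence of successors that leaves $Y$ ends at the same closed item in both hierarchies. Hence $\chi_J$ is unchanged everywhere.

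**Initializing fresh items.** Let $I$ be a fresh item at $X$. Either $X=V$ or $X\in\mathcal U$, and every cluster in the region of $I$ is in $\mathcal U$. So every bichromatic registered edge counted by $f_I$ lies inside a split child. Therefore
$$f_I(A)=\gamma_I+\sum_{Y\text{ split}}g_Y(A\cap Y).\tag{4}$$
Here $\gamma_I$ counts the colour-1 vertices outside the split children, within $X$ if $I$ is open and within $V$ if $I$ is closed. It is computed from cluster sizes.

For a relay, set $o_I=\gamma_I$. For a grid, take snapshots of its at most two chains. By (4), a rectangle query reduces to one range-minimum query in each snapshot. This is the initial oracle required by Lemma 8. Then compute the minimum and witness as in Section 6.1.

**Initializing new chains.** For a fresh open item at $X$, we have $g_X=f_I$ on $\mathcal F(I)$, since no registered edge leaves $X$. By (4), an open item of cost 1 thus contributes either a single entry, or a snapshot of a child's chain with a constant added. By Lemma 13(a), the chain $\mathcal F(X,\tau)$ is a concatenation of these $\hat O(1)$ pieces. We order the pieces by the sizes of their first sets, using $|A|=g_X(A)\bmod n$.

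**Running time.** By Lemma 12, there are $\hat O(D)$ obsolete and fresh items, and $|\mathcal U|=\hat O(D)$. Step 3 therefore takes $\hat O(D)$ time.

Each cluster of $\mathcal U$ is light in the old or the new guide, and (1) holds for both guides. So $|E^*|\le\kappa q|\mathcal U|=\hat O(\kappa D)$. By Lemmas 9 and 14, steps 1, 2 and 4 take $\hat O(\kappa D)$ amortized time. Each change to $\mathcal T$ or $T$ costs $\hat O(\kappa)$ in Lemma 9.

The initial structure is built by the same procedure, with all clusters dirty and no registered edges. Summing over all operations gives total time $\hat O(N_H+\kappa(n+N_\Gamma))$. This proves Theorem 4, and with it Theorem 1. ∎

## 7. Proof of Corollary 2

**Maximal $k$-edge-connected subgraphs.** Repeatedly remove vertices of degree less than $k$; each is a singleton in the answer. At most $2m/k$ vertices remain. If none remains, we are done.

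Call the connected components of the remaining original edges *parts*. Join the parts in a tree pattern by *bundles*, each consisting of $k$ parallel auxiliary edges. Maintain the resulting graph by Theorem 1. While $\lambda<k$, list a minimum cut, delete its edges, and insert a bundle between the ends of one deleted edge.

Such a cut crosses no bundle, and both its sides are connected. Since the bundles join the parts as a tree, the cut splits exactly one part into two. The new bundle restores the tree pattern.

No edge of a $k$-edge-connected subgraph is ever deleted. At termination, every part is $k$-edge-connected, because a cut of one part extends along the tree to a cut of the whole graph of the same size. So the parts are the answer.

There are at most $2m/k$ bundles and hence $O(m)$ updates. These updates depend on earlier outputs, which Theorem 1 allows.

**Strengths.** Suppose all strengths are known to lie in $[a,b]$, initially $[1,m]$. If $a<b$, compute the maximal $k$-edge-connected subgraphs for $k=\lceil(a+b)/2\rceil$.

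Edges inside these subgraphs have strength at least $k$, and keep their strengths when all other edges are removed. We recurse on them with the range $[k,b]$.

The other edges have strength less than $k$, and keep their strengths when these subgraphs are contracted. Indeed, contraction preserves $j$-edge-connectivity, and for $j\le k$ so does expanding a vertex back into a $k$-edge-connected subgraph. We recurse on the contracted graph with the range $[a,k-1]$.

Isolated vertices are discarded. There are $O(\log n)$ levels, and each edge occurs in one subproblem per level.

Finally, consider a call to Theorem 1 on only $n'\ll n$ vertices. If the graph has at least $n'^4$ edges, we instead merge parallel edges and recursively apply a deterministic cubic-time minimum cut algorithm [SW97]. This takes time linear in the number of edges. Otherwise Theorem 1 applies. We run the computation $O(\log n)$ times with a time limit and take the majority partition, which makes the failure probability polynomially small in $n$. ∎
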